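\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\ee}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\bs}{\mathbb{S}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\cov}{\mathrm{Cov}}
\newcommand{\supp}{\operatorname{supp}}
\numberwithin{equation}{section}

\begin{document}
\title[Pinning of surfaces in random environment]{Proof of pinning at all temperatures for surfaces in random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A prediction going back to Huse and Henley says that arbitrarily weak disorder pins an elastic surface at every temperature. Its thermal fluctuations around a favorite position should stay bounded even in two dimensions, where they can diverge in the absence of disorder. We prove this for harmonic surfaces of every dimension $d\ge2$ and every codimension, and for Lipschitz, solid-on-solid and discrete Gaussian surfaces of codimension less than $d$.
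\end{abstract}

\maketitle

\section{Introduction and main results}
At high temperature, a two-dimensional interface in a homogeneous medium is rough: the variance of its height grows like the logarithm of the size of the system. For integer heights this is the theorem of Fr\"ohlich and Spencer \cite{FS}. Huse and Henley \cite{HH} argued in 1985 that impurities hold an interface in energetically favorable positions, so that its behavior on large scales is that of a system at zero temperature. The purpose of this paper is to prove that prediction for the standard height function models. We first say what pinning means.

\subsection{Pinning}
Fix a dimension $d\ge2$ and a codimension $n\ge1$. For vectors, $|\cdot|$ denotes the maximum norm. The space of heights $\bs$ is either $\zz^n$ or $\rr^n$. Given a finite set $\Lambda\subset\zz^d$ and a boundary condition $\tau:\zz^d\to\bs$, a \emph{surface} is a function $\phi:\zz^d\to\bs$ that equals $\tau$ outside $\Lambda$.

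Let $\mu$ be a random probability measure on surfaces, and let $\phi$ and $\phi'$ be two samples from $\mu$, independent given $\mu$. The symbols $\pp$ and $\ee$ refer to all the randomness, including that of $\mu$.

\begin{defn}\label{pindef}
A family of such random measures is pinned if
\[
\frac1{|\Lambda|}\sum_{x\in\Lambda}\pp(|\phi_x-\phi'_x|>t)\to0\quad\text{as }t\to\infty,
\]
uniformly over the family. It is pinned at every site if this remains true when the average over $x$ is replaced by the maximum.
\end{defn}

Pinning does not say that $\phi_x$ is tight. It says that $\phi$ stays close to a single surface determined by $\mu$, which may itself be very rough. To see this, define the \emph{favorite surface} $\phi^*$ by letting each coordinate of $\phi^*_x$ be the smallest $\mu$-median of the same coordinate of $\phi_x$. When $\bs=\zz^n$, also define the overlap
\[
O(\mu):=\frac1{|\Lambda|}\sum_{x\in\Lambda}\mu^{\otimes2}(\phi_x=\phi'_x).
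\]

\begin{prop}\label{favprop}
For every $x$ and $t>0$,
\[
\tfrac12\pp(|\phi_x-\phi'_x|>2t)\le\pp(|\phi_x-\phi^*_x|>t)\le2n\,\pp(|\phi_x-\phi'_x|>t).
\]
If $\bs=\zz^n$, then moreover
\[
\pp\bigl(O(\mu)<\tfrac12(2t+1)^{-n}\bigr)\le\frac2{|\Lambda|}\sum_{x\in\Lambda}\pp(|\phi_x-\phi'_x|>t).
\]
\end{prop}

The proof is in Section \ref{proofsec}. Pinning is stronger than positivity of the overlap, since the latter allows $\mu$ to divide its mass among several positions that are far apart.

\subsection{Surfaces in random environment}
An environment is a random function $\eta_y(h)$ of $y\in\zz^d$ and $h\in\bs$. We consider two kinds.
\begin{itemize}
\item \emph{Lattice environment.} Here $\bs=\zz^n$. The variables $\eta_y(h)$ are i.i.d.\ and nonconstant, and $\ee e^{\lambda|\eta_y(h)|}<\infty$ for all $\lambda$.
\item \emph{Gaussian environment.} Here $\bs=\rr^n$ and
\[
\eta_y(h)=\sigma\int\rho(h-v)\,\xi_y(dv).
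\]
The $\xi_y$ are independent white noises on $\rr^n$, $\sigma$ is a positive number, and $\rho$ is a smooth probability density supported in $[-\frac12,\frac12]^n$.
\end{itemize}
Given a nonrandom probability measure $\nu$ on surfaces, the Gibbs measure is
\[
\mu(d\phi):=\frac1Z e^{H(\phi)}\nu(d\phi),\qquad H(\phi):=\sum_{y\in\Lambda}\eta_y(\phi_y),
\]
where $Z=Z(\eta)$ is the normalizing constant. In a \emph{gradient model}, $\nu$ has density proportional to
\[
\exp\Bigl(-\sum_{y\sim y'}V(\phi_y-\phi_{y'})\Bigr)
\]
with respect to counting or Lebesgue measure on $\bs^\Lambda$. The sum is over the edges that meet $\Lambda$, and $V$ is even and continuous. With $\bs=\zz$, the choices $V(h)=\beta|h|$ and $V(h)=\beta h^2/2$ give the solid-on-solid and discrete Gaussian models. The \emph{harmonic model}, also called the elastic manifold, has $V(h)=\beta\|h\|_2^2/2$ and a Gaussian environment. Changing the temperature multiplies $V$ and $\eta$ by a constant, and this affects none of our hypotheses.

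In the physics literature, the picture of \cite{HH} was developed through Fisher's renormalization group \cite{Fi} and the theory of rare thermal excitations \cite{HF}. M\'ezard and Parisi \cite{MP} computed the free energy in the limit $n\to\infty$; see Ben Arous and Kivimae \cite{BK} for rigorous results in that limit.

Rigorous work on thermal localization has concentrated on $d=1$, where the surface is a directed polymer. Chatterjee \cite{Ch} proved that the overlap is bounded below in probability at low temperature for a class of bounded environments. Li, Sun, Wei and Zhang \cite{LSWZ} recently extended this to the whole strong disorder phase. Tightness around a favorite point was proved in exactly solvable models by Comets and Nguyen \cite{CN} and by Das and Zhu \cite{DZ}. Bates and Chatterjee \cite{BC} obtained positive overlap for general Gaussian disordered systems, under a condition on the derivative of the free energy.

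For $d\ge2$, Bovier and K\"ulske constructed flat states of the solid-on-solid model for $d\ge3$ at low temperature and weak disorder \cite{BoKu1}, and ruled out translation covariant states for $d=2$ \cite{BoKu2}. Dembin, Elboim, Hadas and Peled \cite{DEHP} studied the ground state of the harmonic model. For $d\le3$ they showed that its roughness exponent lies between $(4-d)/(4+n)$ and $(4-d)/4$. To our knowledge, pinning at all temperatures has not been proved before for any of these models in $d=2$.

One difficulty is that the variance cannot detect it. In the harmonic model, a symmetry noticed by Schulz, Villain, Br\'ezin and Orland \cite{SVBO} shows that $\ee\|\phi_x-\phi'_x\|_2^2$ is exactly the same with and without disorder (Lemma \ref{tiltlmm} below). At the center of a square of side $L$ in $\zz^2$, it is of order $\log L$.

\subsection{Results}
The first theorem settles the question for the harmonic model.

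\begin{thm}\label{harmthm}
Consider the harmonic model with any $d\ge2$, $n\ge1$, $\beta>0$ and $\sigma>0$. There are positive constants $C$ and $\alpha$ such that for every finite $\Lambda$, every $\tau$, every $x$ and every $t\ge2$,
\begin{equation}\label{tail}
\pp(|\phi_x-\phi'_x|>t)\le Ct^{-\alpha}.
\end{equation}
Thus the model is pinned at every site. If $d=2$, $n\le3$ and $\Lambda$ ranges over squares, then \eqref{tail} holds for every $\alpha<2-n/2$, with $C$ depending on $\alpha$.
\end{thm}

For $d\ge3$ this follows at once from the variance identity, so the new content is the case $d=2$. For an interface in three-dimensional space ($d=2$, $n=1$) over a square, it shows that all moments of $\phi_x-\phi'_x$ of order less than $3/2$ stay bounded, although the second moment diverges.

The second theorem covers models that have no such symmetry. It applies in particular to interfaces ($n=1$) in every dimension $d\ge2$.

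\begin{thm}\label{genthm}
Let $n<d$, and consider either kind of environment. Fix $K_0>0$, and call a function on $\zz^d$ Lipschitz if it changes by at most $K_0$ along every edge.
\begin{enumerate}
\item[(i)] If $\nu$ is any probability measure on Lipschitz surfaces, then \eqref{tail} holds for every $\alpha<(d-n)/2$, with $C$ independent of $\nu$, $\Lambda$, $\tau$ and $x$.
\item[(ii)] Consider a gradient model with $V(h)\ge c_0|h|^p-1/c_0$ for some $c_0>0$ and $p\ge1$, and with Lipschitz $\tau$. For every $\alpha<p(d-n)/(d+2p)$ there is a constant $C$, independent of $\Lambda$ and $\tau$, such that for all $t\ge2$,
\[
\frac1{|\Lambda|}\sum_{x\in\Lambda}\pp(|\phi_x-\phi'_x|>t)\le Ct^{-\alpha}.
\]
\end{enumerate}
\end{thm}

So the two-dimensional solid-on-solid and discrete Gaussian models are pinned at every temperature, however weak the disorder. Theorem \ref{genthm} and the last assertion of Theorem \ref{harmthm} come from the following criterion, which assumes nothing about the form of $\nu$. Write $B_r(x):=\{y\in\zz^d:|y-x|\le r\}$.

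\begin{thm}\label{critthm}
Consider either kind of environment and any $\nu$. Let $p>0$, $0<\zeta<d/n$ and $K\ge1$. Suppose that a site $x$ satisfies
\begin{equation}\label{osc}
\frac1{|B_r(x)|}\sum_{y\in B_r(x)}\ee|\phi_y-\phi_x|^p\le Kr^{p\zeta}\quad\text{for all }r\ge1.
\end{equation}
Then for all $t\ge2$,
\[
\pp(|\phi_x-\phi'_x|>t)\le CKt^{-\alpha}\sqrt{\log t},\qquad\alpha=\frac{p(d-n\zeta)}{d+2p\zeta},
\]
where $C$ depends only on $d$, $n$, $p$, $\zeta$ and the law of the environment.
\end{thm}

\subsection{Remaining cases and a conjecture}
We do not treat interfaces with overhangs, such as the domain walls of the Ising model itself, nor non-harmonic models with $n\ge d$. In Theorem \ref{genthm}(ii) we average over $x$ because we can verify \eqref{osc} only on average.

We also do not determine the best exponent. For the harmonic model with $d=2$, the divergence of the variance shows that \eqref{tail} fails for $\alpha>2$. The scaling theory of rare excitations \cite{HF} suggests that this is the only obstruction.

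\begin{conj}
For the harmonic model with $d=2$, the bound \eqref{tail} holds for every $\alpha<2$.
\end{conj}

\section{Proofs}\label{proofsec}
Throughout, $c$ and $C$ are positive constants that may change from line to line. They never depend on $\Lambda$, $\tau$, $x$ or the scale under consideration. Averages with respect to $\mu$ are written $\langle\cdot\rangle$. We start with the proposition.

\begin{proof}[Proof of Proposition \ref{favprop}]
The first inequality is the triangle inequality. For the second, suppose that a given coordinate of $\phi_x$ is more than $t$ above, or more than $t$ below, its median. With conditional probability at least $1/2$, the same coordinate of $\phi'_x$ is at the median or on its other side. A sum over the $n$ coordinates gives the claim.

If $\bs=\zz^n$, the Cauchy--Schwarz inequality gives $\mu^{\otimes2}(\phi_x-\phi'_x=v)\le\mu^{\otimes2}(\phi_x=\phi'_x)$ for every $v$. Hence
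\[
(2t+1)^nO(\mu)\ge1-\frac1{|\Lambda|}\sum_{x\in\Lambda}\mu^{\otimes2}(|\phi_x-\phi'_x|>t),
\]
and Markov's inequality finishes the proof.
\end{proof}

Both kinds of environment can be written as
\begin{equation}\label{form}
\eta_y(h)=\sum_{m\in\zz^n}\omega_{y,m}\,\kappa(h-m)+\eta_y^\perp(h).
\end{equation}
Here the \emph{weights} $\omega_{y,m}$ are i.i.d.\ and nonconstant, have all exponential moments, and are independent of $\eta^\perp$. The function $\kappa$ is nonnegative, vanishes for $|h|>1$, and satisfies $\sum_m\kappa(h-m)=1$ on $\bs$. In the lattice case, $\kappa$ is the indicator of the origin and $\eta^\perp=0$. In the Gaussian case, let $Q=[-\frac12,\frac12)^n$ and take $\omega_{y,m}=\sigma\xi_y(m+Q)$ and $\kappa=\rho*1_Q$. The sum in \eqref{form} is then the conditional expectation of $\eta_y(h)$ given the weights.

The first lemma is a substitute for Gaussian integration by parts.

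\begin{lmm}\label{covlmm}
Let $\omega$ have the law of a weight. There are positive constants $c_1$ and $C_1$ with the following property. Let $\Phi$ be a bounded $C^1$ function with $\Phi'=f-g$, where $f,g\ge0$. Suppose that $e^{-3|t|}f(0)\le f(t)\le e^{3|t|}f(0)$ for all $t$, and likewise for $g$. Then
\[
\cov(\omega,\Phi(\omega))\ge c_1\ee f(\omega)-C_1\ee g(\omega).
\]
\end{lmm}
\begin{proof}
Let $\tilde\omega$ be an independent copy of $\omega$, and put $\pi(t):=\ee[(\omega-\tilde\omega)1_{\{\tilde\omega<t<\omega\}}]$. Then
\[
\cov(\omega,\Phi(\omega))=\tfrac12\ee[(\omega-\tilde\omega)(\Phi(\omega)-\Phi(\tilde\omega))]=\int\Phi'(t)\pi(t)\,dt.
\]
The function $\pi$ is nonnegative, its integral is $\var(\omega)>0$, and $\int e^{3|t|}\pi(t)dt<\infty$. So $\int f\pi$ and $\ee f(\omega)$ both lie between $cf(0)$ and $Cf(0)$. The same holds for $g$.
\end{proof}

We turn to Theorem \ref{critthm}. In outline, the argument is as follows. Over a box of side $r$, a surface lies mostly in a slab of some thickness $w$. The average weight in this slab fluctuates by $(r^dw^n)^{-1/2}$, which changes the energy of the surface by $(r^d/w^n)^{1/2}$. If $w^n\ll r^d$, the choice between slabs is therefore made at a very low effective temperature, and one slab should win. We prove this by computing the covariance between the weights and the Gibbs probabilities, and comparing it with an upper bound on the energy. This way of bounding an overlap comes from the study of directed polymers; see Carmona and Hu \cite{CH} and Chatterjee \cite{Ch}. Related bounds for Gaussian maxima appear in \cite{DEZ}.

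The estimate is useful only if the competing slabs can be restricted to a short list without looking at the weights over the box. We obtain the list from the same estimate at a much larger scale, where the winner leads by so much that the small box cannot change the outcome. This gives a recursion over scales.

Fix $x$ satisfying \eqref{osc}, and put
\[
\gamma:=\frac{d+2p\zeta}{n+2p},\qquad a:=\frac{p(d-n\zeta)}{n+2p}.
\]
Fix an integer $M\ge2$ such that $\gamma M\ge\gamma+d/p$ and $aM\ge d+2a$. For $r\ge2$, let
\[
B:=B_r(x),\qquad w:=r^\gamma,\qquad\bar w:=25r^{\gamma M}.
\]
These choices give
\begin{equation}\label{param}
(r^\zeta/w)^p=(w^n/r^d)^{1/2}=r^{-a},\qquad r^d(r^\zeta/\bar w)^p\le r^{-a}.
\end{equation}
At scale $r$ we extend the sum defining $H$ to $\Lambda\cup B$, which does not change $\mu$. The \emph{weights over} a set $S\subset\zz^d$ are the $\omega_{y,m}$ with $y\in S$.

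Let $z$ be a random point of $\rr^n$. Let $\cg$ be the $\sigma$-algebra generated by $z$, $\eta^\perp$ and the weights over $B^c$, and assume that the weights over $B$ are independent of $\cg$. Put $\epsilon_0:=\min\{1/4,c_1/(4C_1)\}$. Call a surface \emph{regular} if
\[
\max_{y\in B}|\phi_y-z|\le2\bar w\quad\text{and}\quad|\{y\in B:|\phi_y-\phi_x|>w\}|\le\epsilon_0|B|.
\]
The \emph{label} of a surface is $\lfloor\phi_x/w\rfloor\in\zz^n$, with the integer part taken in each coordinate. Let $Z_k$ be the integral of $e^H$ with respect to $\nu$ over the regular surfaces with label $k$. The set $\ck:=\{k:Z_k>0\}$ is $\cg$-measurable and has at most $C\bar w^n$ elements. For $A\ge1$, define
\[
\Gamma_A:=\min_{k\in\ck}\sum_{l:\,|l-k|>12}(Z_l/Z_k)^{1/A},
\]
with $\Gamma_A:=0$ if $\ck$ is empty. The next lemma says that one label usually beats all distant labels by a factor much larger than $e^A$.

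\begin{lmm}\label{gaplmm}
For all $r\ge2$ and $A\ge1$, we have $\ee\min\{1,\Gamma_A\}\le CAr^{-a}\sqrt{\log r}$.
\end{lmm}
\begin{proof}
Condition on $\cg$ throughout, and assume that $\ck$ is nonempty. For $k\in\ck$, let $F_k:=\{l\in\ck:|l-k|\ge7\}$ and
\[
P_k:=\frac{Z_k^{1/A}}{D_k},\qquad D_k:=Z_k^{1/A}+\sum_{l\in F_k}Z_l^{1/A}.
\]
The sum of the $P_k$ over any one residue class modulo $7$ is at most $1$. Therefore
\begin{equation}\label{sumP}
\sum_{k\in\ck}P_k\le7^n.
\end{equation}

For $s=(y,m)$ with $y\in B$, let $\theta_l(s):=\partial\log Z_l/\partial\omega_s$. This is the mean of $\kappa(\phi_y-m)$ under $\mu$, conditioned on $\phi$ being regular with label $l$. Define the slab
\[
\cc_k:=\{(y,m):y\in B,\ |m-wk|\le3w\}.
\]
It has at most $|B|(7w)^n$ elements, and it is disjoint from $\cc_l$ for $l\in F_k$. If $\phi$ has label $l$, $|\phi_y-\phi_x|\le w$ and $\kappa(\phi_y-m)>0$, then $(y,m)\in\cc_l$. Regularity thus gives
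\begin{equation}\label{mass}
\sum_{s\in\cc_k}\theta_k(s)\ge(1-\epsilon_0)|B|,\qquad\sum_{s\in\cc_k}\theta_l(s)\le\epsilon_0|B|\quad\text{for }l\in F_k.
\end{equation}

Differentiating, we find $A\,\partial P_k/\partial\omega_s=f_{k,s}-g_{k,s}$, where
\[
f_{k,s}:=\sum_{l\in F_k}\frac{(Z_kZ_l)^{1/A}}{D_k^2}\,\theta_k(s),\qquad g_{k,s}:=\sum_{l\in F_k}\frac{(Z_kZ_l)^{1/A}}{D_k^2}\,\theta_l(s).
\]
The coefficients in each sum add up to $P_k(1-P_k)$. Since $0\le\kappa\le1$, the logarithmic derivatives of $Z_l^{1/A}$ and $D_k$ with respect to $\omega_s$ lie in $[0,1]$. That of $\theta_l(s)$ lies in $[-1,1]$, unless $\theta_l(s)$ vanishes identically. So Lemma \ref{covlmm} applies to $AP_k$ as a function of $\omega_s$, with the other weights fixed. Put $X_k:=\sum_{s\in\cc_k}(\omega_s-\ee\omega_s)$. Summing over $s\in\cc_k$ and using \eqref{mass} and the choice of $\epsilon_0$, we get
\[
A\,\ee(X_kP_k)\ge\tfrac12c_1|B|\,\ee[P_k(1-P_k)].
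\]
Let $\Sigma:=\sum_kP_k(1-P_k)$. Summing over $k$ and using \eqref{sumP}, we obtain
\[
\ee\Sigma\le\frac{CA}{|B|}\,\ee\max_{k\in\ck}|X_k|.
\]
For $0<\lambda\le1$ we have $\ee e^{\pm\lambda X_k}\le\exp(C\lambda^2|B|w^n)$, and hence
\[
\ee\max_{k\in\ck}|X_k|\le\lambda^{-1}\log(2|\ck|)+C\lambda|B|w^n.
\]
Take $\lambda^2=(\log r)/(|B|w^n)$. By \eqref{param}, this yields $\ee\Sigma\le CAr^{-a}\sqrt{\log r}$.

It remains to show that $\min\{1,\Gamma_A\}\le2\cdot13^n\Sigma$. We may assume that $\Sigma\le1/2$. Let $q$ be the probability measure on $\ck$ with $q_k$ proportional to $Z_k^{1/A}$. Then $P_k\ge q_k$ and $1-P_k\ge q(F_k)$, so some $j\in\ck$ has $q(F_j)\le\Sigma$. Among the $13^n$ labels within distance $6$ of $j$, there is a $k$ with $q_k\ge13^{-n}/2$. Every $l\in\ck$ with $|l-k|>12$ belongs to $F_j$. Thus $\Gamma_A\le q(F_j)/q_k\le2\cdot13^n\Sigma$.
\end{proof}

For $S\subset\zz^d$, form a second environment by resampling the weights over $S$. Draw $\phi$ and $\phi'$ independently from the two Gibbs measures, and let
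\[
\delta(S,t):=\pp(|\phi_x-\phi'_x|>t).
\]
Our goal is to bound $\delta(\emptyset,t)$. The following lemma is the recursion.

\begin{lmm}\label{reclmm}
For all $r\ge2$ and $S\subset B_r(x)$,
\[
\delta(S,25r^\gamma)\le2\delta(B_r(x),25r^{\gamma M})+CK(1+|S|\log r)\,r^{-a}\sqrt{\log r}.
\]
\end{lmm}
\begin{proof}
Obtain $\omega'$ from $\omega$ by resampling over $S$, and obtain $\omega''$ from $\omega$ by an independent resampling over $B$. Let $\phi$, $\phi'$ and $\phi''$ be conditionally independent samples from the three Gibbs measures. Take $z:=\phi''_x$. This point has the independence property assumed above. The pairs $(\omega,\omega'')$ and $(\omega',\omega'')$ have the same law, and so do $(\phi,z)$ and $(\phi',z)$. By \eqref{osc}, \eqref{param} and Markov's inequality, each of $\phi$ and $\phi'$ fails to be regular with probability at most
\[
\delta(B,\bar w)+K|B|(r^\zeta/\bar w)^p+K\epsilon_0^{-1}(r^\zeta/w)^p\le\delta(B,\bar w)+CKr^{-a}.
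\]

Over $B$, regular surfaces use only the weights with $|m-z|\le2\bar w+1$. Their number is polynomial in $r$, and they have all exponential moments. So, except on an event of probability $Cr^{-a}$, all of them are at most $\log r$ in absolute value, in both $\omega$ and $\omega'$. In that case $|\log Z'_l-\log Z_l|\le2|S|\log r$ for all $l\in\ck$, where $Z'_l$ is computed from $\omega'$.

Set $A:=1+4|S|\log r$, and let $k$ attain the minimum in $\Gamma_A$. Given the environments and $z$, the probability that $\phi'$ is regular with a label at distance more than $12$ from $k$ is at most
\[
\sum_{|l-k|>12}\frac{Z'_l}{Z'_k}\le e^A\sum_{|l-k|>12}\frac{Z_l}{Z_k}\le(e\Gamma_A)^A.
\]
Being a probability, it is at most $e\min\{1,\Gamma_A\}$. The same bound holds for $\phi$. If both labels are within distance $12$ of $k$, then $|\phi_x-\phi'_x|\le25w$. Lemma \ref{gaplmm} now gives the result.
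\end{proof}

\begin{proof}[Proof of Theorem \ref{critthm}]
Let $r\ge2$ and $r_j:=r^{M^j}$. Put $\delta_0:=\delta(\emptyset,25r^\gamma)$, and for $j\ge1$ put $\delta_j:=\delta(B_{r_{j-1}}(x),25r_j^\gamma)$. Since $aM\ge d+2a$, Lemma \ref{reclmm} gives
\[
\delta_0\le2\delta_1+CKr^{-a}\sqrt{\log r},\qquad\delta_j\le2\delta_{j+1}+CKr_{j-1}^{-a}\quad(j\ge1).
\]
Applying \eqref{osc} to a box that contains a point outside $\Lambda$ shows that $\ee|\phi_x|^p<\infty$. Thus $\delta_j=O(r_j^{-\gamma p})$, with a constant that may depend on $\nu$, and so $2^j\delta_j\to0$. Iterating the recursion, we get
\[
\delta_0\le CKr^{-a}\sqrt{\log r}+CK\sum_{j\ge1}2^jr^{-aM^{j-1}}\le CKr^{-a}\sqrt{\log r}.
\]
Since $a/\gamma=\alpha$, this is the claim for $t=25r^\gamma$. Smaller values of $t$ are covered by increasing $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{genthm}]
In case (i), condition \eqref{osc} holds with $\zeta=1$ for every $p$, and it suffices to take $p$ large.

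In case (ii), let $\psi:=\phi-\tau$ and $X:=\sum_{y\sim y'}|\psi_y-\psi_{y'}|^p$. There is $c_2>0$ such that the sum of $V$ over the edges meeting $\Lambda$ is at least $2c_2X-C|\Lambda|$. The normalizing constant of $\nu$ is at least $e^{-C|\Lambda|}$, as one sees by restricting to $\max_y|\psi_y|\le1$. The sum or integral of $e^{-c_2X}$ over $\bs^\Lambda$ is at most $e^{C|\Lambda|}$, as one sees by keeping only the edges of a spanning forest rooted outside $\Lambda$. Hence $\int e^{c_2X}d\nu\le e^{C|\Lambda|}$. Three applications of Jensen's inequality give
\[
c_2\ee X\le\ee\log\langle e^{c_2X}\rangle\le\log\ee\int e^{c_2X+H}d\nu-\ee\int H\,d\nu\le C|\Lambda|.
\]

By Minkowski's inequality, $\sum_x|\psi_{x+v}-\psi_x|^p\le(d|v|)^pX$ for all $v\in\zz^d$. Let $I_x(r)$ be the left side of \eqref{osc}. Since $\tau$ is Lipschitz, it follows that $\sum_{x\in\Lambda}I_x(r)\le C|\Lambda|r^p$. For any $\zeta>1$, condition \eqref{osc} holds at $x$ with
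\[
K_x:=1+C\sum_{j\ge0}2^{-jp\zeta}I_x(2^j),
\]
and $\sum_{x\in\Lambda}K_x\le C|\Lambda|$. Apply Theorem \ref{critthm} with $\zeta$ close to $1$, and average over $x$.
\end{proof}

The rest of the paper concerns the harmonic model. For $s:\zz^d\to\rr^n$, define the shifted environment $\eta^s_y(h):=\eta_y(h+s_y)$. It has the same law as $\eta$. Shifting by the harmonic extension of $\tau$ lets us assume that $\tau=0$. Then $\nu$ is the centered Gaussian measure associated with the inner product
\[
(\phi,s):=\beta\sum_{y\sim y'}(\phi_y-\phi_{y'})\cdot(s_y-s_{y'}).
\]

We will use Gaussian concentration \cite[Chapter 5]{BLM} in the following form. Let $Y=\int e^Hd\pi$ for some nonzero finite measure $\pi$, and let $S\subset\Lambda$. As a function of the white noises over $S$, $\log Y$ is Lipschitz with constant $\sigma\|\rho\|_2|S|^{1/2}$. Therefore, if $\ee_S$ integrates over these noises only,
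\begin{equation}\label{conc}
\ee_S\exp\bigl(\lambda(\log Y-\ee_S\log Y)\bigr)\le e^{C\lambda^2|S|}\quad\text{for all }\lambda\in\rr.
\end{equation}

The identity in the next lemma is the one from \cite{SVBO}. The inequality is a positive temperature version of the basic estimate in \cite{DEHP}.

\begin{lmm}\label{tiltlmm}
If $s$ vanishes outside $\Lambda$, then $\ee\var_\mu((\phi,s))=(s,s)$. Moreover, for every $p\ge1$,
\[
(\ee|(\phi,s)|^p)^{1/p}\le C_p\,(s,s)^{1/2}\,|\supp s|^{1/4}.
\]
\end{lmm}
\begin{proof}
Assume that $s\ne0$. The change of variables $\phi\mapsto\phi+\lambda s$ gives
\[
\Psi(\lambda):=\log\langle e^{\lambda(\phi,s)}\rangle=\tfrac12\lambda^2(s,s)+\log Z(\eta^{\lambda s})-\log Z(\eta).
\]
It also shows that $\Psi''(\lambda)$ is the Gibbs variance of $(\phi,s)$ in the environment $\eta^{\lambda s}$, so that $\ee\Psi''(\lambda)$ does not depend on $\lambda$. By Tonelli's theorem,
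\[
(s,s)=\ee(\Psi(1)+\Psi(-1))=\int_{-1}^1(1-|\lambda|)\,\ee\Psi''(\lambda)\,d\lambda=\ee\Psi''(0).
\]

Next, $\log Z(\eta^{\lambda s})$ and $\log Z(\eta)$ have the same conditional law given the noises outside $\supp s$. By \eqref{conc}, their difference has $L^p$ norm at most $C_p|\supp s|^{1/2}$. By Markov's inequality, $\lambda(\phi,s)-\Psi(\lambda)$ exceeds $t$ with probability at most $e^{-t}$. So for $\lambda>0$, the positive part of $(\phi,s)$ has $L^p$ norm at most
\[
\tfrac12\lambda(s,s)+C_p\lambda^{-1}|\supp s|^{1/2}.
\]
Optimize over $\lambda$, and repeat with $-s$.
\end{proof}

In the remaining lemmas, $d=2$. We first verify \eqref{osc} for squares. The decomposition by polynomials in the Laplacian is of the kind introduced by Bauerschmidt \cite{Ba}.

\begin{lmm}\label{sqlmm}
If $\Lambda$ is a square, then $\ee|\phi_y-\phi_x|^p\le C_p|y-x|^{p/2}$ for all $x\in\Lambda$, $y\in\zz^2$ and $p\ge1$.
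\end{lmm}
\begin{proof}
Let $\Lambda=\{1,\ldots,L-1\}^2$. We may assume that $y\in\{0,\ldots,L\}^2$, with the convention that the unit mass $1_y$ is zero if $y\notin\Lambda$. Put $r:=|y-x|$. The Dirichlet Laplacian $-\Delta$ on $\Lambda$ has orthonormal eigenfunctions
\[
\varphi_k(v)=\frac2L\sin\frac{\pi k_1v_1}L\sin\frac{\pi k_2v_2}L,\qquad k\in\Lambda.
\]
The eigenvalues $\lambda_k$ lie in $(0,8)$ and are comparable to $|k|^2/L^2$. So at most $CL^2\lambda$ of them are less than $\lambda$, and $(\varphi_k(x)-\varphi_k(y))^2\le CL^{-2}\min\{1,r^2\lambda_k\}$.

Write $\lambda=8\sin^2\theta$ and $F_m(\lambda):=\sin^2(m\theta)/(m\sin\theta)^2$. This is a polynomial in $\lambda$ of degree $m-1$, with $F_m(0)=1$. Let $G_m:=F_m-F_{2m}$. Then
\[
0\le G_m(\lambda)=\frac{\sin^4(m\theta)}{m^2\sin^2\theta}\le C\min\Bigl\{m^2\lambda,\frac1{m^2\lambda}\Bigr\},
\]
and $\sum_mG_m=1$ on $(0,8)$, where $m$ runs over $1,2,4,\ldots$. Since $G_m(\lambda)/\lambda$ is a polynomial of degree less than $2m$, the function
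\[
s_m:=(-\Delta)^{-1}G_m(-\Delta)(1_x-1_y)
\]
is supported on at most $Cm^2$ sites. Grouping the eigenvalues dyadically, we get
\[
(s_m,s_m)=\beta\sum_k\frac{G_m(\lambda_k)^2}{\lambda_k}(\varphi_k(x)-\varphi_k(y))^2\le C\min\{1,r^2/m^2\}.
\]
The $i$th coordinate of $\phi_x-\phi_y$ equals $\beta^{-1}\sum_m(\phi,s_me_i)$, where $e_i$ is the $i$th unit vector of $\rr^n$. By Lemma \ref{tiltlmm}, its $L^p$ norm is at most
\[
C_p\sum_m\min\{1,r/m\}\,m^{1/2}\le C_pr^{1/2}.\qedhere
\]
\end{proof}

With this lemma, Theorem \ref{critthm} handles squares when $n\le3$. For general $n$ and $\Lambda$ we use a different argument. The variance identity forces two samples to be nearly parallel over a large box. If they are also far apart, then the second follows a shape dictated by the first, in an environment that is no better than an independent one. We show that following a prescribed shape costs too much free energy for this to happen.

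Let $R$ be a large integer, let $B$ now denote a square of $R\times R$ sites, and put
\[
W:=R^{1/(100n)}.
\]
Let $\nu_0$ be the Gaussian reference measure on $B$ with zero boundary values, and let $H_B(\psi):=\sum_{y\in B}\eta_y(\psi_y)$. For $g:B\to\rr^n$, define
\[
Z_0:=\int e^{H_B}d\nu_0,\qquad Z_{0,g}:=\int e^{H_B(\psi)}\,1\Bigl\{\sum_{y\in B}|\psi_y-g_y|^2\le4W^2R^2\Bigr\}\,\nu_0(d\psi).
\]
Let $f_R:=\ee\log Z_0$. The next lemma bounds the cost of confinement. It rests on the same balance between elastic energy and disorder as the roughness lower bound in \cite{DEHP}.

\begin{lmm}\label{conflmm}
For all large $R$ and every nonrandom $g$, we have $\ee\log Z_{0,g}\le f_R-R^{7/4}$.
\end{lmm}
\begin{proof}
Put
\[
\ell:=\lfloor R^{1/8}\rfloor,\qquad N:=\lceil W^{2n}\rceil,\qquad\lambda:=\ell^{-1}W^{-n/2}.
\]
Place $J:=\lfloor R/(3\ell)\rfloor^2$ disjoint squares of side $3\ell$ in $B$. Let $D_1,\ldots,D_J$ be their central squares of side $\ell$. Together these contain at least $R^2/10$ sites. Let $\chi_j(y):=\max\{0,1-\mathrm{dist}(y,D_j)/\ell\}$, so that $(\chi_j,\chi_j)\le C$. Choose $i_1,\ldots,i_J$ independently and uniformly from $\{-N,\ldots,N\}$, and set
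\[
s:=30W\sum_ji_j\chi_je_1.
\]
Then $s$ has mean zero, and $(s,s)$ has mean at most $CJN^2W^2$.

For each $j$, the regions
\[
\mathcal R_{j,i}:=\{(y,v):y\in D_j,\ |v-g_y-30Wie_1|\le11W\},\qquad|i|\le N,
\]
are disjoint. Modify the white noise by adding the constant density $\lambda$ on $\bigcup_j\mathcal R_{j,i_j}$. Write $\tilde\ee$ for expectation under this modified law, including the average over the $i_j$. We estimate $\tilde\ee\log Z_0$ from both sides.

The likelihood ratio for adding $\lambda$ on a single region has mean $1$ and second moment $\exp(\lambda^2\ell^2(22W)^n)=\exp(22^n)$. The likelihood ratio of the modified noise over $D_j$ is an average of $2N+1$ independent ratios of this kind. Its second moment is thus at most $1+C/N$. By Jensen's inequality and independence over $j$, the modified noise has relative entropy at most $CJ/N$ with respect to white noise. The entropy inequality and \eqref{conc} give
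\begin{equation}\label{up}
\tilde\ee\log Z_0\le f_R+\inf_{t>0}\Bigl(\frac{CJ}{Nt}+CtR^2\Bigr)\le f_R+CR\sqrt{J/N}.
\end{equation}

For the lower bound, change variables by $s$, restrict the integral, and apply Jensen's inequality. This gives
\[
\log Z_0(\eta)\ge\log Z_{0,g}(\eta^s)-(\bar\psi,s)-\tfrac12(s,s),
\]
where $\bar\psi$ is the mean surface under the restricted Gibbs measure in the environment $\eta^s$. Under the modified law, $\eta^s$ is independent of $s$. Indeed, for every value of $s$ it is generated by a white noise with $\lambda$ added on $\bigcup_j\mathcal R_{j,0}$. Hence $\tilde\ee(\bar\psi,s)=0$.

A surface counted in $Z_{0,g}$ has $|\psi_y-g_y|>10W$ at no more than $R^2/25$ sites. So it has $|\psi_y-g_y|\le10W$ at $R^2/20$ or more sites of $\bigcup_jD_j$. The added density raises its potential by $\sigma\lambda$ at each of these sites, and lowers it nowhere. Therefore
\begin{equation}\label{low}
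\tilde\ee\log Z_0\ge\ee\log Z_{0,g}+\sigma\lambda R^2/20-CJN^2W^2.
\end{equation}
Finally, $\lambda R^2\ge R^{1.87}$, while $R\sqrt{J/N}\le CR^{1.865}$ and $JN^2W^2\le CR^{1.81}$. Comparing \eqref{up} and \eqref{low} proves the lemma.
\end{proof}

The last lemma applies this with $g$ determined by the first sample. The dependence between that sample and the environment is handled by a correlation inequality, as Dembin, Elboim and Peled \cite{DEP} did for geodesics. We need Pitt's theorem \cite{Pi}: increasing functions of a Gaussian vector with nonnegative covariances are nonnegatively correlated. By approximation, it applies to the partition functions below.

\begin{lmm}\label{scalelmm}
Let $u:=\phi-\phi'$. For every $\Lambda$, every $x$ and every integer $R\ge2$,
\[
\pp(R^2\le|u_x|\le R^4)\le C/W.
\]
\end{lmm}
\begin{proof}
We may assume that $R$ is large. Let
\[
B:=x+\{1,\ldots,R\}^2,\qquad\bar B:=x+\{0,\ldots,R+1\}^2,\qquad\partial:=\bar B\setminus B.
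\]
Under $\nu$, the variance of a coordinate of $\phi_y-\phi_x$ is at most $\beta^{-1}$ times the effective resistance between $x$ and $y$ in $\zz^2$. So by Lemma \ref{tiltlmm},
\begin{equation}\label{par}
\ee|u_y-u_x|^2\le C\log R\quad\text{for all }y\in\bar B.
\end{equation}
If some $y\in\bar B$ lies outside $\Lambda$, then $u_y=0$ and the claim follows from \eqref{par}. So assume that $\bar B\subset\Lambda$.

For $b:\partial\to\rr^n$, let $h^b$ be its harmonic extension to $B$, and let $\nu_b$ be the law of $h^b+\psi$ with $\psi\sim\nu_0$. Put $Z_b:=\int e^{H_B}d\nu_b$. By shift invariance, $\ee\log Z_b=f_R$ for every nonrandom $b$. When a surface is written in place of $b$, we mean its restriction to $\partial$. We will discard four exceptional events.

\emph{Step 1.} Let $E_1$ be the event that $\sum_{y\in\bar B}|u_y-u_x|^2>W^2R^2$. By \eqref{par},
\[
\pp(E_1)\le CW^{-2}\log R\le C/W.
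\]

\emph{Step 2.} Let $E_2$ be the event that $\max_{y\in B}|\phi_y-h^\phi_y|>R^2$. The $i$th coordinate of $\phi_y-h^\phi_y$ is $(\phi,s)$ with $s=\beta^{-1}G_B(\cdot,y)e_i$, where $G_B$ is the inverse of the Dirichlet Laplacian on $B$. Here $(s,s)\le C\log R$ and $|\supp s|\le R^2$. Lemma \ref{tiltlmm} with $p=2$ and a union bound give $\pp(E_2)\le CR^{-1}\log R$.

\emph{Step 3.} Let $E_3$ be the event that $\log Z_{\phi'}<f_R-R^{3/2}$. Let $\tilde\eta$ be obtained from $\eta$ by resampling the noises over $B$, independently of everything else. By the Markov property of $\nu$,
\[
\frac{Z(\tilde\eta)}{Z(\eta)}=\Bigl\langle\frac{Z_{\phi'}(\tilde\eta)}{Z_{\phi'}(\eta)}\Bigr\rangle.
\]
By \eqref{conc}, the logarithm of the left side has $L^1$ norm at most $CR$. Markov's inequality under $\mu$ then shows that the positive part of $\log Z_{\phi'}(\tilde\eta)-\log Z_{\phi'}(\eta)$ has mean at most $CR$. Since $\phi'$ is independent of the resampled noises, \eqref{conc} also gives $\ee|\log Z_{\phi'}(\tilde\eta)-f_R|\le CR$. Hence $\pp(E_3)\le CR^{-1/2}$.

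\emph{Step 4.} For the moment let $\phi$ be a nonrandom surface. Call $b$ \emph{admissible} if the vector $v:=b_x-\phi_x$ satisfies
\[
R^2\le|v|\le R^4\quad\text{and}\quad\max_{y\in\partial}|b_y-\phi_y-v|\le WR.
\]
For $j=1,2$, let
\[
Y_j(\phi,b):=\int e^{H_B(\psi)}\,1\Bigl\{\sum_{y\in B}|\psi_y-\phi_y-v|^2\le j^2W^2R^2\Bigr\}\,\nu_b(d\psi).
\]
The admissible $b$ form a translate of a fixed set, of diameter at most $CR^4$ in a space of dimension at most $CR$. Choose an $R^{-4}$-net of that set with at most $e^{CR\log R}$ points, and translate it along with the set. Let $E_4(\phi)$ be the event that
\[
\log Y_2(\phi,b)>f_R-2R^{3/2}\quad\text{for some $b$ in the net.}
\]
Each $Y_2(\phi,b)$ has the law of $Z_{0,g}$ with $g=\phi+v-h^b$. By Lemma \ref{conflmm}, \eqref{conc} and a union bound,
\begin{equation}\label{fixed}
\pp(E_4(\phi))\le e^{-cR^{3/2}}\quad\text{for every nonrandom }\phi.
\end{equation}

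We claim that the same bound holds when $\phi$ is drawn from $\mu$. The probability in question is
\begin{equation}\label{rand}
\int\ee\bigl[1_{E_4(\phi)}\,e^{H(\phi)}/Z\bigr]\,\nu(d\phi).
\end{equation}
For fixed $\phi$, write $\eta=\eta^{\mathrm{in}}+\eta^{\mathrm{out}}$, where $\eta^{\mathrm{in}}_y$ is generated by the noise within distance $1/2$ of $\phi_y$. The two fields are independent, and $H(\phi)$ depends only on the first. Every surface counted in $Y_2(\phi,b)$ satisfies $|\psi_y-\phi_y|\ge R^2-2WR>1$ on $B$. So $E_4(\phi)$ is an increasing event for $\eta^{\mathrm{out}}$ alone. The function $1/Z$ is decreasing in $\eta^{\mathrm{out}}$, and this field has nonnegative covariances because $\rho\ge0$. Pitt's theorem, applied conditionally on $\eta^{\mathrm{in}}$, bounds the integrand in \eqref{rand} by $\pp(E_4(\phi))\,\ee[e^{H(\phi)}/Z]$. The claim follows from \eqref{fixed}, because $\int e^Hd\nu=Z$.

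\emph{Step 5.} Suppose that neither $E_2$ nor $E_4(\phi)$ occurs. Let $b$ be admissible, and let $\tilde b$ be a nearest point of the net. By the maximum principle, $|h^b-h^{\tilde b}|\le R^{-4}$ and $|h^b-h^\phi-v|\le WR$ on $B$. Every $\psi$ counted in $Y_1(\phi,b)$ is counted in $Y_2(\phi,\tilde b)$, and satisfies $|\psi-h^b|\le R^2+2WR$ on $B$. The Gaussian density is a product over $O(R^2)$ edges, so the logarithms of the densities of $\nu_b$ and $\nu_{\tilde b}$ at such a $\psi$ differ by at most $CR^2\cdot R^2\cdot R^{-4}=C$. Consequently,
\begin{equation}\label{allb}
Y_1(\phi,b)\le C\exp(f_R-2R^{3/2})\quad\text{for all admissible }b.
\end{equation}

Now suppose that $R^2\le|u_x|\le R^4$ and that $E_1$ does not occur. Then the restriction of $\phi'$ to $\partial$ is admissible, and its restriction to $B$ is counted in $Y_1(\phi,\phi')$. Condition on $\eta$, on $\phi$, and on the values of $\phi'$ outside $B$. This determines admissibility and the events $E_2$, $E_3$ and $E_4(\phi)$. The conditional probability that $\phi'$ is counted in $Y_1(\phi,\phi')$ equals $Y_1(\phi,\phi')/Z_{\phi'}$. If the boundary values are admissible and none of these three events occurs, \eqref{allb} bounds this ratio by $C\exp(-R^{3/2})$. Adding the probabilities of the four exceptional events proves the lemma.
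\end{proof}

\begin{proof}[Proof of Theorem \ref{harmthm}]
If $d\ge3$, the variance of $\phi_x$ under $\nu$ is bounded uniformly in $\Lambda$ and $x$. Lemma \ref{tiltlmm} and Chebyshev's inequality then give \eqref{tail} with $\alpha=2$.

Let $d=2$ and $t\ge4$. Put $R_0:=\lfloor\sqrt t\rfloor$ and $R_{j+1}:=R_j^2$. The intervals $[R_j^2,R_j^4]$ cover $[t,\infty)$. By Lemma \ref{scalelmm},
\[
\pp(|\phi_x-\phi'_x|>t)\le C\sum_{j\ge0}R_j^{-1/(100n)}\le Ct^{-1/(200n)}.
\]
This proves \eqref{tail} for all $n$ and all $\Lambda$.

Finally, let $d=2$ and $n\le3$, and let $\Lambda$ be a square. By Lemma \ref{sqlmm}, condition \eqref{osc} holds with $\zeta=1/2<d/n$ for every $p\ge1$. The exponent in Theorem \ref{critthm} is then $p(2-n/2)/(2+p)$, which tends to $2-n/2$ as $p\to\infty$.
\end{proof}

\end{document}
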